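\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\alph{enumi})}
\newcommand{\Rl}{\mathbb R}
\newcommand{\Cl}{\mathbb C}
\newcommand{\Hil}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fA}{\mathfrak A}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bp}{\mathbf p}
\newcommand{\Hf}{H_{\rm f}}

\title{\bf Wedge-local quantum field theories\\ with particle production in four dimensions}
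\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract.}
The interacting wedge-local theories known on four-dimensional Minkowski space, such as those obtained by warped convolution, scatter only by a phase. We construct models without cutoffs in which particles exchange momentum and are produced. They derive from the planar cubic interaction, which at weak coupling is shown to define a Poincar\'e covariant, twisted local quantum field of positive energy. Its particles obey Boltzmann statistics and have a Lorentz invariant S-matrix with non-zero $2\to2$ and $2\to3$ amplitudes. Below any prescribed energy, the theory is asymptotically complete if the coupling is weak enough. After adding heavy free fields the twist can be removed, which yields wedge-local nets with the same amplitudes.}

\section{Introduction}

No theory with non-trivial scattering is known to satisfy the Haag-Kastler axioms in four dimensions. The situation is better if localization is only required in {\em wedges}, the Poincar\'e transforms of $W_R=\{x\in\Rl^4:x_1>|x_0|\}$. A {\em wedge-local net} assigns to each wedge $W$ a von Neumann algebra $\fA(W)$ with cyclic vacuum vector. The assignment must be isotonous, covariant under a positive energy representation of the Poincar\'e group, and local in the sense that $\fA(W')\subset\fA(W)'$. Interacting nets of this kind arise from free ones by deformation \cite{GL07,BS08,BLS11,Lec12}. Dappiaggi, Lechner and Morfa-Morales have carried the main technique, warped convolution, over to curved spacetimes \cite{DLM11}.

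The interaction in these models is very restricted. Each particle keeps its momentum, and no particles are created. The S-matrix is a phase which depends on a wedge and is not Lorentz invariant \cite{GL07,BS08,Lec12,DD23}. Richer collision processes have been obtained only in lower dimensions, see for example \cite{EEF76,BT13}. The paper \cite{DLM11} ends by asking for further deformations which respect covariance and wedge-locality. To our knowledge, it has remained open whether any wedge-local net in four dimensions can describe momentum transfer or particle production. We show here that both are possible.

Our starting point is the warped free field at infinite deformation parameter. Pairings with a crossing carry oscillating phases and drop out of its $n$-point functions. What remains is the free field $\phi$ on the unsymmetrized Fock space, {\em cf.} \cite{CL23}. It is fully Poincar\'e covariant and {\em twisted local},
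\begin{align}\label{twist}
 [Z\phi(x)Z^*,\,\phi(y)]=0\qquad\text{for spacelike }x-y\,,
\end{align}
where $Z$ reverses the order of tensor factors. In perturbation theory, the same phases select the planar diagrams \cite{Fil96}. This suggests deforming $\phi$ by summing the planar diagrams of a cubic interaction with coupling constant $g$. For small $g$, we prove the following.
\begin{enumerate}
\item The sum defines a Poincar\'e covariant field of positive energy on a Hilbert space. It has bounded field operators and satisfies \eqref{twist} (Theorem~\ref{thm:field}). The vacuum is unique, and there is an isolated mass shell (Corollary~\ref{cor:spectrum}).
\item For each $E$ there is $g_E>0$ such that for $|g|\le g_E$, all states of mass less than $E$ are scattering states (Theorem~\ref{thm:complete}).
\item The S-matrix is Lorentz invariant, and for $g\neq0$ it describes momentum transfer and particle production (Theorem~\ref{thm:amplitudes}).
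\item The same amplitudes occur in a wedge-local net without twist (Theorem~\ref{thm:net}).
\end{enumerate}

Convergence of Euclidean planar expansions goes back to 't~Hooft \cite{tH82,tH83} and Rivasseau \cite{Riv84}. Master fields on Minkowski space, and their left and right versions, have been discussed formally in \cite{AV96,HS99}. For a different limit of cubic models on Moyal space, reflection positivity of the two-point function was shown in \cite{GSW18}. These works do not provide a net of operator algebras or a rigorous collision theory. Statements b) and c) are analogues of results for weakly coupled $P(\phi)_2$ models, namely two- and three-particle completeness \cite{SZ76,CD82} and the asymptotic expansion of the S-matrix \cite{EEF76}.

In Section~\ref{sec:euclid}, we sum the Euclidean series. The cubic action is unbounded below, so positivity cannot be inherited from a matrix integral, and we derive it from the diagrams. In Section~\ref{sec:mink}, we construct the field on Minkowski space and compare its low energy states with those of the free theory. Section~\ref{sec:scatt} treats scattering and the wedge-local net. Conclusions, including what is left open, are given in Section~\ref{sec:concl}.

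\section{Euclidean setup}\label{sec:euclid}

In this section we define the Schwinger functions of the model and prove their reflection positivity. The bare mass is set to one. We write $x=(x_0,\bx)$ and $\om=(\bp^2+1)^{1/2}$, and denote by $C$ the kernel of $(1-\Delta)^{-1}$ on $\Rl^4$. Its spatial Fourier transform is $e^{-|x_0|\om}/2\om$. A {\em source} at time $t$ is a measure $f=\delta_t\otimes h$ with $h\in\mathcal S(\Rl^3)$, and we put $\|h\|:=\|h\|_1+\|h\|_\infty$. A {\em word} is a tensor product $F=f_1\cdots f_n$ of $n\ge0$ sources. The letter $c$ stands for constants which may change from line to line, but do not depend on the coupling or on the diagram at hand.

\subsection{Planar diagrams and their sum}

\begin{definition}\label{def:diagram}
A diagram $G$ with $n$ legs is a finite graph drawn without crossings in a closed disc, taken up to isotopy. It has $n$ univalent external vertices, numbered along the boundary, and $|G|$ trivalent inner vertices. Every non-empty set of inner vertices is required to be left by at least two edges. A bubble is a pair of vertices joined by two edges.
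\end{definition}

The requirement excludes vacuum components and tadpoles. Severing all edges outside a spanning forest rooted at the external vertices turns $G$ into $n$ planar binary trees and a non-crossing pairing of their leaves. So there are at most $c^{n+k}$ diagrams with $|G|=k$. The connected ones have $n\le k+2$.

The amplitude $\mathcal A_G(F)$ is formed by assigning $C(x-y)$ to each edge, and integrating the inner vertices over $\Rl^4$ and the $j$-th external vertex against $f_j$. In each bubble, we replace $C^2$ by
\begin{align}
 \Pi_\kappa(x):=C(x)^2\,1_{|x|>1/\kappa}-c_\kappa\delta(x)\,,\qquad
 c_\kappa:=\int_{|x|>1/\kappa}C^2\,,\quad\kappa>1\,,
\end{align}
and then let $\kappa\to\infty$. This is the mass renormalization.

Later on we will decompose edges and bubbles, and therefore estimate more general amplitudes. Let $\eps:=1/20$ and $w(x):={\rm dist}(x_0,\mathbb Z)^{-\eps}$. We allow on each edge outside the bubbles a symmetric kernel $L$, locally Lipschitz off the diagonal. On each bubble we allow a symmetric kernel $N$ or $\Pi_\kappa-N$. These kernels have to satisfy
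\begin{equation}\label{kernels}
\begin{split}
 |L(x,y)|+|x-y|\,|\nabla_xL(x,y)|&\le c\,|x-y|^{-2}e^{-3|x-y|/4}\,,\\
 |N(x,y)|&\le c\,w(x)\,|x-y|^{\eps-4}e^{-3|x-y|/4}\,.
\end{split}
\end{equation}

\begin{proposition}\label{prop:bound}{\bf(Bounds on diagrams)}
Let $G$ be connected and carry kernels as above. In each bubble of the form $\Pi_\kappa-N$, integrate over a suitable one of the two vertices. The remaining integrand has a majorant which is independent of $\kappa$, linear in each $|h_j|$, and has integral at most
\begin{align}\label{bound}
 c^{|G|+1}\,e^{-R/4}\,\|h_i\|_1\prod_{j\ne i}\|h_j\|_\infty\,.
\end{align}
Here $i$ is arbitrary, the $h_j$ need only be measurable, and $R$ is the largest distance between the supports of two sources.
\end{proposition}
\begin{proof}
Let $u(x):=|x|^{-2-\eps}e^{-2|x|/3}$ and $d:=|x-y|$. We first show
\begin{align}\label{onebubble}
 |(\Pi_\kappa L)(x,y)|+(|N||L|)(x,y)\le c\,w(x)\,u(x-y)\,.
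\end{align}
By scaling, the second term is at most $c\,w(x)d^{\eps-2}e^{-3d/4}$. The first is bounded by $\int C(\xi)^2|L(x+\xi,y)-L(x,y)|\,d\xi$, where $C(\xi)^2\le c|\xi|^{-4}e^{-3|\xi|/2}$. On $|\xi|<d/2$, the gradient bound gives $c\,d^{-2}e^{-3d/4}$. On $|\xi|>d/2$, the two summands separately give $c\,(d^{-2}+d^{-2-\eps})e^{-3d/4}$. This proves \eqref{onebubble}.

Different bubbles are disjoint. Hence $G$ consists of maximal chains $L_0b_1L_1\cdots b_rL_r$ of $r+1$ edges and $r\ge0$ bubbles. We integrate over the vertex shared by $b_j$ and $L_j$, and majorize the chain by $c^{r+1}u\,w\,u\cdots w\,u$. With $\tilde u(x):=u(x)e^{|x|/2}$, we claim
\begin{align*}
 \int\tilde u(x-\xi)\,w(\xi)\,k(\xi-y)\,d\xi\le c\,|x-y|^{-1}
 \qquad\text{for }k=\tilde u\text{ and for }k=|\cdot|^{-1}.
\end{align*}
After multiplication by $|x-y|\le|x-\xi|+|\xi-y|$, the integrands decay exponentially. Besides $w$, they have two point singularities, of orders at most $2+\eps$ and $1+\eps$. So H\"older's inequality on unit cubes, with exponents $21/2$, $7/4$ and $3$, proves the claim. By induction, the chain is bounded by $c^{r+1}v_r(x-y)e^{-|x-y|/4}$, where
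\[
 v_0(x)=|x|^{-2}e^{-|x|/4}\,,\qquad v_r(x)=|x|^{-1}e^{-|x|/4}\quad(r\ge1)\,.
\]
The spare exponentials along a path between two sources supply the factor $e^{-R/4}$.

Now regard each chain as a single line. A line ending in a source contributes $v_r*|f_j|$, and $\|v_r*|f_j|\|_p\le c\|h_j\|_p$ for $p=1,\infty$. This settles the case of a single chain. Otherwise, the remaining inner vertices form a connected graph with lines $e$ and functions $v_e$. We have to bound the integral of $\prod_ev_e$ over all vertices but one by $c^{|G|}$.

Give $e$ the weight $3/5$ if it contains no bubble, and $2/5$ otherwise. By Definition~\ref{def:diagram}, a set of $a$ vertices spans at most $(3a-2)/2$ lines. Their total weight is at most $a-1$. For $a\ne2$ this is immediate. For $a=2$ it holds because one of two parallel lines must contain a bubble. By Edmonds' description of the forest polytope \cite{Edm71}, these inequalities mean that the weight is a convex combination of indicator functions of forests. Extending the forests, we find a probability distribution $(p_T)$ on spanning trees such that $\theta_e:=\sum_{T\ni e}p_T$ is at least the weight of $e$. H\"older's inequality gives
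\begin{align*}
 \int\prod_ev_e=\int\prod_T\Big(\prod_{e\in T}v_e^{1/\theta_e}\Big)^{p_T}\le\prod_e\|v_e\|_{1/\theta_e}\,.
\end{align*}
As $v_0\in L^1\cap L^{5/3}$ and $v_1\in L^1\cap L^{5/2}$, the proof is finished.
\end{proof}

At fixed $\kappa$, the proof also applies to $|\Pi_\kappa|$, with constants depending on $\kappa$, so all integrals converge absolutely. The limit $\kappa\to\infty$ exists by dominated convergence. Hence there is $g_0>0$ such that for complex $|g|\le2g_0$,
\begin{align}\label{schwinger}
 \fS(F):=\sum_Gg^{|G|}\mathcal A_G(F)\qquad\text{satisfies}\qquad|\fS(f_1\cdots f_n)|\le c^n\prod_j\|h_j\|\,.
\end{align}
We will decrease $g_0$ finitely many times without comment. The functional $\fS$ is invariant under cyclic permutation and reversal of words, and defines real, Euclidean invariant distributions on $\Rl^{4n}$. It is continuous in the times of the sources, because a chain convolved with a source has an integrable Fourier transform. If $\fS^T$ denotes the sum over connected diagrams, then
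\begin{align}\label{cumulants}
 \fS(f_1\cdots f_n)=\sum_\pi\prod_{X\in\pi}\fS^T(f_X)\,.
\end{align}
Here $\pi$ runs over the non-crossing partitions of $\{1,\dots,n\}$, and $f_X$ is the subword with indices in $X$.

\subsection{Cuts and reflection positivity}

Suppose that the legs of a diagram are divided into two consecutive groups, called left and right. A {\em cut} is a partition of the vertices into two sides, containing the left and the right external vertices respectively, such that each vertex is joined to an external vertex within its own side. A {\em half-diagram} with $n$ legs and $r$ {\em ends} is a diagram with $n+r$ legs, in which every component contains one of the first $n$.

\begin{lemma}\label{lem:cut}
Severing the edges between the two sides is a bijection from diagrams with a cut to pairs of half-diagrams with equally many ends. Its inverse glues the mirror image of the first half to the second, joining ends with the same number.
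\end{lemma}
\begin{proof}
Choose spanning forests of the two sides, rooted at the external vertices. Their complement is a disc, in which the other edges are disjoint chords. So the chords between the two sides are linearly ordered. Up to isotopy, there is exactly one arc which separates the sides and crosses just these chords, once each. Cutting along this arc is inverse to gluing.

It remains to check the requirement of Definition~\ref{def:diagram}. A set of inner vertices on one side is left by the same edges before and after cutting. A set meeting both sides is left by at least one edge within each side.
\end{proof}

Let $\theta$ be the time reflection, and let $g$ be real from now on. For words with times $\ge0$, we put
\begin{align}
 (f_1\cdots f_n,\,F'):=\fS(\theta\bar f_n\cdots\theta\bar f_1\,F')\,.
\end{align}
To see that this form is positive, we select a random cut in each diagram. The rule is the watershed cut of image analysis \cite{CBNC09}; weights from random spanning trees were used to resum Feynman graphs in \cite{RW14}.

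\begin{proposition}\label{prop:rp}{\bf(Reflection positivity)}
The form $(\cdot,\cdot)$ is positive semi-definite.
\end{proposition}
\begin{proof}
Write $C=C^b+C^d$ with $C^b(x,y):=C(|x_0|+|y_0|,\bx-\by)$. The Dirichlet kernel $C^d$ vanishes unless $x_0y_0>0$, and
\begin{align}\label{gram}
 C^b(x,y)=\langle k_x,k_y\rangle_{L^2(\Rl_+\times\Rl^3)}\,,\qquad
 k_x(s,\cdot):=e^{-(|x_0|+s)\om}\delta_{\bx}\ge0\,,\quad k_{\theta x}=k_x\,.
\end{align}
We expand each amplitude by colouring the edges with $b$ and $d$. A bubble with two $d$-edges gets the kernel $(C^d)^2\,1_{|x-y|>1/\kappa}-c_\kappa\delta$. All other edges carry $C^b$ or $C^d$ without cutoff. The argument of $C$ in the definition of $C^b$ has length at least $\max(|x-y|,|x_0|)$. So $L=C^b,C^d$ and $N=CC^b$ satisfy \eqref{kernels}, and $0\le C^2-(C^d)^2\le2CC^b$. By Proposition~\ref{prop:bound}, the sum $(F,F')_\kappa$ over coloured diagrams converges absolutely, and tends to $(F,F')$ as $\kappa\to\infty$. It suffices to treat fixed $\kappa$.

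If a path of $d$-edges joins a left to a right leg, the amplitude vanishes. In any other diagram, give the $d$-edges the label $2$, and the $b$-edges independent labels, uniformly distributed in $[0,1]$. Almost surely, exactly one cut has the following property.
\begin{itemize}
\item[$(*)$] Each severed edge $e$ is a $b$-edge. Each of its endpoints is joined to an external vertex by a path within its own side, whose labels all exceed that of $e$.
\end{itemize}
To see this, insert the edges in the order of decreasing labels, and reject an edge if it would create a path from a left to a right leg. The rejected edges define a cut satisfying $(*)$. Conversely, if a cut satisfies $(*)$, induction along this order shows that precisely its severed edges are rejected.

Given the labels $s_1,\dots,s_r$ of the severed edges, $(*)$ is the conjunction of one condition on each half. For a coloured half-diagram $\Gamma$ whose $r$ ends are $b$-edges, let $p_\Gamma(s_1,\dots,s_r)$ be the probability of that condition. Form the amplitude of $\Gamma$ with sources $F$, replacing the edge leading to the $j$-th end by the vector $k_y$, where $y$ is the position of its other vertex. Multiplying by $g^{|\Gamma|}p_\Gamma$, we obtain
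\[
 \Psi_\Gamma(F)\in L^2(\Rl_+\times\Rl^3\times[0,1])^{\otimes r}\,.
\]
Square integrability holds since the amplitude of $\Gamma$ glued to its mirror image converges absolutely. We regard these vectors as elements of the direct sum over $r$.

All kernels are real and invariant under simultaneous reflection of their arguments. Reflect the variables of the left half and use \eqref{gram}. This shows that $\langle\Psi_\Gamma(F),\Psi_{\Gamma'}(F')\rangle$ is the contribution of the glued diagram to $(F,F')_\kappa$, times the probability that its cut satisfies $(*)$. For each diagram, these probabilities add up to one. So by Lemma~\ref{lem:cut} and absolute convergence,
\[
 (F,F')_\kappa=\lim_{l\to\infty}\Big\langle\sum_{|\Gamma|\le l}\Psi_\Gamma(F),\sum_{|\Gamma'|\le l}\Psi_{\Gamma'}(F')\Big\rangle\,.
\]
This is a limit of positive semi-definite forms.
\end{proof}

\section{The planar field on Minkowski space}\label{sec:mink}

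We now pass to real time. The Schwinger functions are not symmetric under permutations, so the reconstruction of \cite{OS73} has to be adapted. This is done in Section~\ref{sec:field}. In Section~\ref{sec:low}, we determine the states of low energy.

\subsection{Covariance and twisted locality}\label{sec:field}

Let $\mathcal E$ be the Hilbert space defined by $(\cdot,\cdot)$, and $\Om$ the empty word. Reversal of words gives a unitary involution $Z$, and spatial translations act unitarily. We also consider the shift of words by a time $t\ge0$, and
\begin{align}
 \varphi(h)F:=(\delta_0\otimes h)F\,,\qquad\varphi'(h)F:=F(\delta_0\otimes h)=Z\varphi(h)ZF\,.
\end{align}
For real $h$, each of these three maps $T$ is symmetric. The Schwarz inequality then gives $\|TF\|\le\|F\|^{1-2^{-k}}\|T^{2^k}F\|^{2^{-k}}$. Letting $k\to\infty$ and using \eqref{schwinger}, we see that the shifts form a continuous contraction semigroup $e^{-tH}$, and that $\|\varphi(h)\|\le c\|h\|$. For $f\in\mathcal S(\Rl^4)$, we put
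\begin{align}\label{field}
 \phi(f):=\int dt\,e^{itH}\varphi(f(t,\cdot))e^{-itH}\,,\qquad\phi'(f):=Z\phi(f)Z\,.
\end{align}
Let $\Hil\subset\mathcal E$ be the closed subspace generated from $\Om$ by both fields. Let $\fF(O)$ be the von Neumann algebra on $\Hil$ generated by the $\phi(f)$ with ${\rm supp}\,f\subset O$.

\begin{theorem}\label{thm:field}
Let $|g|\le g_0$. Then $\phi$ is a hermitian field with $\|\phi(f)\|\le c\int dt\,\|f(t,\cdot)\|$, and the following holds.
\begin{enumerate}
\item $\phi$ transforms as a scalar under a positive energy representation $U$ of the proper orthochronous Poincar\'e group on $\Hil$, which fixes $\Om$ and commutes with $Z$.
\item $\phi'(f)\Om=\phi(f)\Om$, and $[\phi(f),\phi'(f')]=0$ for spacelike separated supports. Hence $Z\fF(O')Z\subset\fF(O)'$.
\item $\Om$ is cyclic for $\fF(O)$ for each non-empty open set $O$.
\end{enumerate}
\end{theorem}
\begin{proof}
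a) Consider a vacuum expectation value of fields $\phi,\phi'$ at times $t_1,\dots,t_n$, smeared in space. It is the continuous boundary value of a function holomorphic for ${\rm Im}\,t_1<\dots<{\rm Im}\,t_n$. At $t_j=i\tau_j$, this function equals $\fS$ on sources at the times $\tau_j$, in an order determined by the positions of the primes. By Euclidean invariance, it is annihilated there by $\sum_j(t_j\partial/\partial x_{j,1}+x_{j,1}\partial/\partial t_j)$. This identity continues analytically and passes to the boundary. So all expectation values are invariant under boosts, and clearly also under translations and rotations. This defines $U$, with time translations $e^{itH}$ and $H\ge0$. It commutes with $Z$ because $Z$ exchanges the two fields and fixes $\Om$.

b) The first claim and $[\varphi(h),\varphi'(h')]=0$ hold by definition. With $\la$ in the Poincar\'e group and $\bx\ne\by$, the map $(\la,\bx,\by)\mapsto(\la(0,\bx),\la(0,\by))$ is a submersion onto the spacelike separated pairs. Pull back the distribution $[\phi(x),\phi'(y)]$, and test it with $u(\la)h(\bx)h'(\by)$, where all supports are compact and those of $h,h'$ are disjoint. The result is
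\[
 \int d\la\,u(\la)\,U(\la)[\varphi(h),\varphi'(h')]U(\la)^*=0\,.
\]
Indeed, replace the two times $0$ by small parameters $s,s'$. Both expressions are continuous in $s,s'$, and by covariance they agree after smearing in $s,s'$. As pullback under a surjective submersion is injective, the commutator vanishes.

c) Choose mutually spacelike open sets $O_1,\dots,O_n\subset O$. For ${\rm supp}\,f_j\subset O_j$, part b) gives $\phi(f_1)\cdots\phi(f_n)\Om=\phi'(f_n)\cdots\phi'(f_1)\Om$. By the Reeh-Schlieder argument, which uses only the spectrum condition, restricting the supports does not change the closed span of either side. So $\overline{\fF(O)\Om}$ is invariant under both fields, and equals $\Hil$.
\end{proof}

We also need cluster properties and control of the $g$-dependence at real times. Let each of $z_1,\dots,z_{n-1}$ be zero or have positive real part, and consider
\[
 \W_n(z;h_1,\dots,h_n):=\langle\Om,\varphi(h_1)e^{-z_1H}\varphi(h_2)\cdots e^{-z_{n-1}H}\varphi(h_n)\Om\rangle\,.
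\]
Define $\W^T_n$ by the relation \eqref{cumulants}, adding up the $z_j$ between consecutive elements of a block. For real $z$, it coincides with $\fS^T$. Put $\vartheta:=1-\frac2\pi\max_j|\arg z_j|$ with $\arg0:=0$, and write $h_\bx$ for the translate of $h$. The next proof follows Bernstein's argument for separately analytic functions.

\begin{lemma}\label{lem:smooth}
$\W_n^T$ is smooth in $g\in[-g_0,g_0]$. For all $n,k,l$, there is a Schwartz norm $\|\cdot\|_{\mathcal S}$ such that
\begin{align}
 |\partial_g^k\W^T_n(z;h_{1,\bx_1},\dots,h_{n,\bx_n})|\le\vartheta^{-2k-l-1}\big(1+\max|\bx_i-\bx_j|\big)^{-l}\prod_j\|h_j\|_{\mathcal S}\,.
\end{align}
\end{lemma}
\begin{proof}
Let first the $h_j$ have compact supports, with largest mutual distance $R$. The function $\W^T_n$ is holomorphic in the non-zero $z_j$, and bounded by $M:=c^n\prod\|h_j\|$. For real $z$, it is holomorphic in $|g|<2g_0$ and bounded there by $Me^{-R/4}$. By Vitali's theorem, it is continuous in $g\in[-g_0,g_0]$ for all $z$.

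Expand it in Chebyshev polynomials $T_\nu(g/g_0)$. The coefficients $a_\nu(z)$ are holomorphic and bounded by $2M$. For real $z$, they are bounded by $2M\,2^{-\nu}e^{-R/4}$. Apply the three lines theorem along $\la\mapsto(|z_j|e^{\la\arg z_j/\max|\arg z_i|})_j$, $0\le{\rm Im}\,\la\le\pi/2$. This yields
\[
 |a_\nu(z)|\le2M\,(2^{-\nu}e^{-R/4})^\vartheta\,.
\]
Since $|T_\nu^{(k)}|\le(1+\nu)^{2k}$ on $[-1,1]$, the series may be differentiated. Its $k$-th derivative is bounded by a multiple of $M\vartheta^{-2k-1}e^{-\vartheta R/4}$, and hence of $M\vartheta^{-2k-l-1}(1+R)^{-l}$. The general case follows by a partition of unity on the unit scale.
\end{proof}

Holomorphic functions with such polynomial bounds have tempered boundary values, whose seminorms are controlled by the bounds. So smoothness in $g$ and rapid spatial decrease also hold for the truncated functions of the fields $\phi(f_j)$, uniformly in $g$ and continuously in $f_j\in\mathcal S(\Rl^4)$. The same is true if the first few factors are time zero fields $\varphi(h_j)$. The Taylor series of $\W_n^T$ at $g=0$ starts at order $n-2$, with the tree diagrams.

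\subsection{States of low energy}\label{sec:low}

Let $\F:=\bigoplus_{n\ge0}L^2(\Rl^3)^{\otimes n}$ be the unsymmetrized Fock space, and $H_0$ the second quantization of $\om$. Define Wick ordered words recursively by
\[
 f_1\cdots f_n=\sum_{X\subset\{1,\dots,n\}}\prod_Y\fS(f_Y)\;{:}f_X{:}\,,
\]
where $Y$ runs over the maximal intervals in the complement of $X$. By planarity, Wick ordering a word removes exactly the diagrams with a component whose legs all belong to that word. Let $\eta$ be the Schwartz function with Fourier transform $\sqrt{2\om}\,e^{-\om/2}$, and put
\begin{align}
 I(\psi_1\otimes\dots\otimes\psi_n):={:}(\delta_0\otimes\eta*\psi_1)\cdots(\delta_0\otimes\eta*\psi_n){:}\;\in\Hil\,.
\end{align}
This map intertwines the spatial translations. The next result shows that it misses no states of low energy. The proof uses a renewal decomposition, as in Ornstein-Zernike theory \cite{CI02}.

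\begin{proposition}\label{prop:compare}{\bf(Comparison with the free theory)}
The map $I:\F\to\Hil$ is bounded, and
\begin{align}
 \|I^*I-e^{-H_0}\|\le c\,|g|\,,\qquad\|II^*-e^{-H}\|\le c\,|g|^{1/3}\,.
\end{align}
\end{proposition}
\begin{proof}
{\em Step 1: Bounds.} Put $f_{t,\by}:=\delta_t\otimes\eta_\by$, and let $k\ge0$ be an integer. The kernel of $I^*e^{-kH}I$ is a sum over diagrams with left sources $f_{0,\by_i}$ and right sources $f_{k,\by'_j}$. All components have both left and right legs, so they are linearly ordered. A component without inner vertex contributes $e^{-(k+1)\om}$, whose kernel is positive with integral at most $e^{-1}$. For the other components, apply the Schur test to the majorant of Proposition~\ref{prop:bound}. Integration over $\by$ replaces $|\eta_\by|$ by a constant, so those with $v\ge1$ inner vertices together contribute at most $(c|g|)^v$. With $\sigma:=10c|g|\le1$, the diagrams with at least $l$ inner vertices therefore add up to an operator of norm at most
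\begin{align}\label{tail}
 \sigma^l\sum_{s\ge0}\Big(e^{-1}+\sum_{v\ge1}10^{-v}\Big)^s\le2\sigma^l\,.
\end{align}
For $k=0$, this gives boundedness of $I$ and the first estimate.

We call $j-1<x_0<j$ the $j$-th {\em slab}. The bound \eqref{tail} survives any restriction on the slabs in which the inner vertices lie. To see this, write $\Pi_\kappa=(\Pi_\kappa-N)+N$, where $N$ is the part of $\Pi_\kappa$ with arguments in different slabs. It satisfies \eqref{kernels}. In $\Pi_\kappa-N$, the slab of one vertex determines that of the other, so the restriction does not interfere with the integrations in Proposition~\ref{prop:bound}.

Now fix a word $F$, and let $\hat I:=(F,I):\Cl\oplus\F\to\mathcal E$. The bound \eqref{tail} holds for all four blocks of $\hat I^*e^{-kH}\hat I$, up to a factor depending on $F$. Indeed, in the blocks involving $F$, each component contains a source of $F$, and \eqref{bound} controls the kernels in $L^1\cap L^\infty$.

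{\em Step 2: Renewal.} Consider a diagram for $\hat I^*e^{-nH}\hat I$ with given positions of the vertices. The left legs have times $\le0$, and the right legs have times $\ge n$. For $1\le j\le n$, let $\Sigma_j$ be the set of vertices joined to a right leg by a path on which all vertices have times $\ge j$. Let $\La_j$ be the set of vertices joined to a left leg by a path avoiding $\Sigma_j$. The $\La_j$ increase with $j$, and each is the left side of a cut. Its severed edges have their right endpoints in $\Sigma_j$, and their left endpoints at times $<j$.

Call the $j$-th slab {\em free} if all these left endpoints have times $\le j-1$. A slab which is not free contains an inner vertex. Conversely, suppose that the severed edges of some cut have left endpoints at times $\le j-1$, and right endpoints which are joined to right legs, within the right side, through times $\ge j$. Then $\Sigma_j$ lies in the right side and contains these right endpoints. So the left side is $\La_j$, and the slab is free.

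At each free slab $j$, we split the diagram according to Lemma~\ref{lem:cut}, and use
\[
 C(x-x')=\int d^3y\,(C*f_{j-1,\by})(x)\,(C*f_{j,\by})(x')\,,\qquad x_0\le j-1\,,\quad x_0'\ge j\,.
\]
A severed bubble has length at least one, and there $\Pi_\kappa=C^2$. The piece between consecutive free slabs $j<j'$ is a translated diagram for $I^*e^{-kH}I$, with $k=j'-j-1$. It is subject to three restrictions:
\begin{itemize}
\item the neighbours of its right legs have times $\le j'-1$;
\item the neighbours of its left legs are joined to right legs through times $\ge j$;
\item none of its $k$ slabs is free.
\end{itemize}
The last restriction refers to the piece alone. For $j<i<j'$, all right endpoints of the cut at $j'$ lie in $\Sigma_i$, and all left endpoints of the cut at $j$ lie in $\La_i$. So $\Sigma_i$ and $\La_i$ can be computed within the piece. The first and last pieces obey the analogous restrictions. By the converse noted above, any sequence of such pieces glues to a configuration with exactly the prescribed free slabs.

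Let $a_k$, $M_k$, $b_k$ be the sums of the first, middle and last pieces with $k$ slabs. Let $d_k$ be the part of $\hat I^*e^{-kH}\hat I$ without free slab. The splitting is done at finite $\kappa$, and the bounds of Step 1 allow the limit $\kappa\to\infty$. With $M:=\sum_k\zeta^kM_k$, and $a,b,d$ defined likewise, we have shown for small $\zeta$
\begin{align}\label{renewal}
 \hat I^*(1-\zeta e^{-H})^{-1}\hat I=d+\zeta\,a\,(1-\zeta M)^{-1}b\,.
\end{align}
All diagrams in $a_k,M_k,b_k,d_k$ have at least $k$ inner vertices. By \eqref{tail}, the four series converge for $|\zeta|<1/\sigma$. We indicate their blocks by subscripts $F$ and $I$. For $|\zeta|\le R$ and $1\le R\le1/(2\sigma)$, each of $M,a_I,b_I,d_{II}$ equals $e^{-H_0}+O(|g|R)$, independently of $F$.

{\em Step 3: Conclusion.} Let $Y:=e^{-H}-II^*$. For small $\zeta$, put
\[
 \Psi:=(1-\zeta Y)^{-1}F\,,\qquad\upsilon:=I^*\Psi\,,\qquad\xi:=(1-\zeta M)^{-1}(b_F-\zeta b_I\upsilon)\,.
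\]
Then $(1-\zeta e^{-H})\Psi=F-\zeta I\upsilon$, and \eqref{renewal} gives
\begin{align*}
 \begin{pmatrix}\xi\\ \upsilon\end{pmatrix}
 =\begin{pmatrix}b_F\\ d_{IF}\end{pmatrix}
 +\zeta\begin{pmatrix}M&-b_I\\ a_I&-d_{II}\end{pmatrix}\begin{pmatrix}\xi\\ \upsilon\end{pmatrix},
 \qquad\langle F,\Psi\rangle=d_{FF}-\zeta d_{FI}\upsilon+\zeta a_F\xi\,.
\end{align*}
The matrix equals $Q+O(|g|R)$, where $Q=e^{-H_0}\left(\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\right)$. Since $Q^2=0$, the operator $(1-\zeta Q)^{-1}=1+\zeta Q$ has norm $O(R)$. So the system has a unique solution, holomorphic on $|\zeta|<R$, as long as $c|g|R^3<1$. Then $\langle F,(1-\zeta Y)^{-1}F\rangle$ extends holomorphically to this disc, and the spectral measure of the selfadjoint operator $Y$ in $F$ is supported in $[-1/R,1/R]$. As $R$ does not depend on $F$ and the words are total, $\|Y\|\le c|g|^{1/3}$.
\end{proof}

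We write $\om_m:=(\bp^2+m^2)^{1/2}$ and $\tilde f(p):=\int f(x)e^{i(p_0x_0-\bp\bx)}dx$, and use a hat for spatial Fourier transforms.

\begin{corollary}\label{cor:spectrum}{\bf(Mass spectrum)}
The mass spectrum of $U$ is contained in $\{0,m\}\cup[\frac32,\infty)$. The eigenspace for mass $0$ is $\Cl\Om$. The eigenspace for mass $m$ is irreducible with spin zero. It can be identified with $L^2(\Rl^3)$ in such a way that the component of $\phi(f)\Om$ in it has Fourier transform $\gamma\,(2\om_m)^{-1/2}\tilde f(\om_m,\bp)$. Both $m$ and $\gamma>0$ are $1+O(|g|^{1/3})$.
\end{corollary}
\begin{proof}
Restrict all operators to spatial momenta $|\mathbf P|\le\delta$, where $0<\delta\le\frac12$. There $H_0$ has spectrum $\{0\}\cup[1,\sqrt{1+\delta^2}]\cup[2,\infty)$. Off their kernels, $I^*I$ and $II^*$ are equivalent under a unitary intertwining $\mathbf P$. So the spectrum of $H$ lies within $O(|g|^{1/3})$ of this set, uniformly in $\delta$. Moreover, projections which are close in norm and commute with $\mathbf P$ are equivalent under a unitary commuting with $\mathbf P$. Hence the first two spectral subspaces of $H$ are $\Cl\Om$ and a copy of $L^2(|\bp|\le\delta)$.

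Letting $\delta\to0$ and using Lorentz invariance, we find that the mass spectrum on $\Om^\perp$ lies within $O(|g|^{1/3})$ of $\{1\}\cup[2,\infty)$. On the part near $1$, the momentum has multiplicity one. So this part is irreducible with spin zero. The form of the one-particle vectors follows from covariance. The estimate for $\gamma$ follows by applying $I$ to a one-particle vector with momenta $|\bp|\le\frac12$.
\end{proof}

\section{Scattering theory}\label{sec:scatt}

With an isolated mass shell at hand, we construct collision states, prove their completeness at bounded energy, and compute the leading amplitudes. The wedge-local net is obtained in Section~\ref{sec:net}. From now on, $\F$ carries the free Poincar\'e representation of mass $m$, with Hamiltonian $\Hf$. We may assume $|m-1|<1/20$ and $|\gamma-1|<1/2$.

\subsection{Collision states}

For $\hat\psi\in C_0^\infty(\Rl^3)$, define Haag-Ruelle operators by
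\begin{align}
 B_t(\psi):=\phi(f_t)\,,\qquad
 \tilde f_t(p):=\gamma^{-1}\sqrt{2\om_m}\;\hat\psi(\bp)\,\alpha(p_0-\om_m)\,e^{it(p_0-\om_m)}\,.
\end{align}
Here $\alpha\in C_0^\infty(\Rl)$ is real, independent of $g$, and satisfies $\alpha(0)=1$. Its support is so small that all $p\in{\rm supp}\,\tilde f_t$ have positive energy and mass between $0.9$ and $1.1$. Then $B_t(\psi)\Om=\psi$ for all $t$.

Fix $n_0\in\mathbb N$ and a momentum cutoff $\rho\in C_0^\infty(\Rl^3)$ with $0\le\rho\le1$. Constants may now depend on these data. We also write $\rho$ for the operator $\bigoplus_{n\le n_0}\rho^{\otimes n}$ on $\F$. Put
\begin{align}
 J(\psi_1\otimes\dots\otimes\psi_n):=B_0(\rho\psi_1)\cdots B_0(\rho\psi_n)\Om\,,\qquad K:=HJ-J\Hf\,,
\end{align}
with $J:=0$ for $n>n_0$. Let $D$ be multiplication by $\min_k(1+|\bx_k-\bx_{k+1}|)^2$ for $n\ge2$, and by $1$ for $n\le1$.

\begin{lemma}\label{lem:gram}
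$J$ and $K$ are bounded, and for $s\in\Rl$,
\begin{align*}
 \|D^2J^*e^{isH}JD^{-2}\|+\|D^2J^*e^{isH}KD^2\|&\le c\,(1+|s|)^c\,,\\
 \|D^2(J^*J-\rho^2)D^2\|+\|D^2K^*KD^2\|&\le c\,|g|\,.
\end{align*}
None of these operators connects particle numbers $\le1$ with particle numbers $\ge2$, and $K$ and $J^*J-\rho^2$ vanish on the former.
\end{lemma}
\begin{proof}
The operator $e^{itH}Je^{-it\Hf}$ arises from $J$ by replacing $B_0$ with $B_t$. So $iK$ is the sum of the terms in which one $B_0$ is replaced by its derivative $\dot B_0$, and $\dot B_0\Om=0$.

Expand the matrix elements by \eqref{cumulants}. Say that a block has type $(a,b)$ if it contains $a$ annihilating and $b$ creating factors. By conservation of energy and momentum, it vanishes unless $a=b=1$ or $a,b\ge2$. So each term is a tensor product of integral operators acting on consecutive variables. By Lemma~\ref{lem:smooth}, their kernels decrease rapidly in all differences, with bounds polynomial in $s$.

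A block with $a,b\ge2$ is $O(|g|)$ and absorbs any power of $D$ on both sides. A product of blocks of type $(1,1)$ vanishes if it contains $\dot B_0$. Otherwise it equals $\rho^2e^{is\Hf}$, a convolution with a Schwartz function, which remains bounded under conjugation by $D^2$.
\end{proof}

In the following, {\em wave packets} are functions $\psi_j$ whose Fourier transforms lie in $C_0^\infty(\Rl^3)$ and have mutually disjoint supports. Their tensor products are total in $\F$.

\begin{proposition}\label{prop:moller}{\bf(Wave operators)}
There are isometries $\Om_\pm:\F\to\Hil$ intertwining the Poincar\'e representations, with the following property. For given wave packets, there is $\delta>0$ such that
\begin{align}\label{hr}
 B_{t_1}(\psi_1)\cdots B_{t_n}(\psi_n)\Om=\Om_\pm(\psi_1\otimes\dots\otimes\psi_n)+O(t^{-\infty})
\end{align}
as $t\to\infty$, uniformly in $g$ and in $\pm t_j\in[t,(1+\delta)t]$. On the range of $\Om_\pm$, the twist $Z$ reverses the order of the tensor factors.
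\end{proposition}
\begin{proof}
The sets of four-vectors $(1,\bp/\om_m)$, $\bp\in{\rm supp}\,\hat\psi_j$, have mutually spacelike compact neighbourhoods $\Gamma_j$. For small $\delta$, the test function of $B_{t_j}(\psi_j)$ is supported in $\pm t\Gamma_j$, up to an error $O(t^{-\infty})$ in each Schwartz norm \cite{Hep65}. These norms grow polynomially in $t$.

We use the swapping argument of Duell \cite{Due18}. Let $A_1,\dots,A_n$ be any smeared fields $\phi$ with these two properties, and suppose $A_k\Om=0$ for some $k$. Then
\begin{align}\label{swap}
 A_1\cdots A_n\Om=O(t^{-\infty})\,.
\end{align}
Indeed, if $k<n$, write $A_n\Om=ZA_nZ\Om$ and commute $ZA_nZ$ to the far left, using Theorem~\ref{thm:field} b). Repeat this until $A_k$ acts on $\Om$.

By \eqref{swap}, all $t_j$-derivatives of the left side of \eqref{hr} are $O(t^{-\infty})$. This gives convergence at the stated rate. It also follows from \eqref{swap} that the limit is unchanged if one factor is replaced by another with the same localization and the same one-particle vector. So it does not depend on $\alpha$. For $\la$ near the identity, we may in particular replace $U(\la)B_t(\psi_j)U(\la)^*$ by $B_t(U(\la)\psi_j)$. As the group is connected, covariance follows. Swapping all factors gives the claim about $Z$.

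If $\rho\Psi=\Psi$ for a linear combination $\Psi$ of such products, the limit is that of $e^{itH}Je^{-it\Hf}\Psi$. On particle numbers $\ge2$ we have $D^{-1}e^{-it\Hf}\Psi\to0$, since the wave packets separate. So Lemma~\ref{lem:gram} gives $\|\Om_\pm\Psi\|=\|\Psi\|$.
\end{proof}

The particles thus obey Boltzmann statistics, and the S-matrix $S:=\Om_+^*\Om_-$ commutes with the Poincar\'e group.

\subsection{Asymptotic completeness}

\begin{theorem}\label{thm:complete}
For each $E>0$ there is $g_E>0$ such that for $|g|\le g_E$, the ranges of $\Om_+$ and $\Om_-$ contain all vectors in $\Hil$ of mass less than $E$. In particular, $S$ is unitary at centre of mass energies below $E$.
\end{theorem}
\begin{proof}
Choose $n_0\ge E+1$, and $\rho=1$ on $|\bp|\le E+1$. Choose a real $\chi\in C_0^\infty(-1,E+1)$ which equals $1$ on $[0,E]$. Let $P_E$ be the spectral projection of $H$ for $[0,E]$. We write $\approx$ for equality up to terms tending to zero in norm as $g\to0$.

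{\em Step 1: The operator $Y:=\chi(H)(1-JJ^*)$ satisfies $Y\approx0$.} Put $\chi_1(\la):=\chi(\la)e^\la$. Proposition~\ref{prop:compare} gives $e^{-H}I\approx II^*I\approx Ie^{-H_0}$. Polynomial approximation then gives $\chi_1(H)I\approx I\chi_1(H_0)$.

At bounded particle number, $I^*J$ is a finite sum of tensor products of truncated functions, as in Lemma~\ref{lem:gram}. Each block involves both sides, by Wick ordering and conservation of energy. So Lemma~\ref{lem:smooth} and Corollary~\ref{cor:spectrum} yield $I^*J\approx e^{-H_0/2}\rho$ there. We also have $I^*I\approx e^{-H_0}$, $J^*J\approx\rho^2$ and $\rho\chi_1(H_0)=\chi_1(H_0)$. Expanding the square shows $(I-Je^{-H_0/2})\chi_1(H_0)\approx0$. Hence
\[
 \chi(H)\approx\chi_1(H)II^*\approx Je^{-H_0/2}\chi_1(H_0)I^*\,.
\]
Since $(1-JJ^*)J\approx J(1-\rho^2)$, we obtain $Y^*\approx0$.

{\em Step 2: An effective Hamiltonian.} For small $g$, the operator $1-Y$ is invertible, and $P_E(1-Y)=P_EJJ^*$. So $P_EJ$ maps onto $P_E\Hil$. Moreover, $X:=J^*(1-Y)^{-1}K$ satisfies $P_EJX=P_EK$, that is,
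\begin{align}\label{intertwine}
 H\,P_EJ=P_EJ\,(\Hf+X)\,.
\end{align}
We claim $\|DXD\|\le c|g|^{1/4}$. Let $X_k:=J^*Y^kKD$. By Lemma~\ref{lem:gram}, $\|X_k\|\le c\|Y\|^k|g|^{1/2}$. On the other hand, $X_k$ is a sum of $2^k$ terms
\[
 \pm(J^*\chi(H)^{j_1}J)\cdots(J^*\chi(H)^{j_{l-1}}J)(J^*\chi(H)^{j_l}KD)\,,\qquad j_1+\dots+j_l=k\,,\quad l\le k+1\,.
\]
For $j\ge1$, write $\chi(H)^j$ as an integral over $e^{isH}$. The Schwartz norms of $\chi^j$ grow polynomially in $j$, so Lemma~\ref{lem:gram} gives $\|D^2X_k\|\le c^{k+1}$. As $\|DX_k\|^2\le\|X_k\|\,\|D^2X_k\|$, summation over $k$ proves the claim once $\|Y\|$ is small.

Let $\tilde\rho$ be a second cutoff, equal to one on ${\rm supp}\,\rho$. Extend it to $\F$ like $\rho$, but by zero on particle numbers $\le1$. Then $X=\tilde\rho X\tilde\rho=A^*(DXD)A$ with $A:=D^{-1}\tilde\rho$.

{\em Step 3: A resolvent bound.} We show, uniformly in $m$,
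\begin{align}\label{kato}
 \beta:=\sup_{\zeta\notin\Rl}\|A(\Hf-\zeta)^{-1}A^*\|<\infty\,,
\end{align}
following Iorio and O'Carroll \cite{IO72}. Let $A_k:=(1+|\bx_k-\bx_{k+1}|)^{-2}$. This function is square integrable in the difference variable, and $D^{-1}\le\sum_kA_k$. So it suffices to bound $\int dt\,|\langle\Phi,A_k\tilde\rho^2e^{-it\Hf}A_l\Psi\rangle|$ for unit vectors $\Phi,\Psi$.

For $k=l$, fix the total momentum of the pair. Its energy is a function of the relative momentum with positive definite Hessian. By stationary phase, the kernel of the cut off evolution is $O((1+|t|)^{-3/2})$, and so is the norm of the operator in question. For $|k-l|=1$, the evolutions of all particles except the common one can be moved outside. At fixed positions of the others, the same decay follows from the kernel of that particle. For $|k-l|\ge2$, let $u_k(t)$ be the cut off evolution of the $k$-th pair. The integrand is at most $\|A_lu_l(t)^*\Phi\|\,\|A_ku_k(t)\Psi\|$. Both factors are bounded in $L^2(dt)$, since $\|A_ku_k(t)u_k(s)^*A_k\|$ is integrable in $t-s$ as in the first case.

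{\em Step 4: Conclusion.} We apply a theorem of Kato \cite[Thms.~1.5 and 3.9]{Kat66}. It states that if \eqref{kato} holds and $\beta\|M\|<1$, then $e^{it(\Hf+A^*MA)}e^{-it\Hf}$ has strong limits $w_\pm$ as $t\to\pm\infty$, which are bounded and boundedly invertible. For small $g$, this applies to $M=DXD$. By \eqref{intertwine},
\[
 P_E\,\Om_\pm\rho=\lim_{t\to\pm\infty}e^{itH}P_EJe^{-it\Hf}=P_EJ\,w_\pm\,,
\]
and the right side maps onto $P_E\Hil$. The range of $\Om_\pm$ is closed and Poincar\'e invariant. So it contains $P_E\Hil$ and all its Lorentz transforms, whose closed span contains all vectors of mass less than $E$.
\end{proof}

\subsection{Momentum transfer and particle production}

Let $k\ge2$, and let $p_1,p_2,q_1,\dots,q_k$ be momenta of mass one with $\sum q_j=p_1+p_2$. Consider the tree diagrams with legs in the cyclic order $q_k,\dots,q_1,p_1,p_2$, and put
\begin{align}
 \mathcal T_k:=\sum_{\rm trees}\;\prod_{\text{inner edges }e}\frac1{1-Q_e^2}\,,
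\end{align}
where $Q_e$ is the momentum through $e$. No denominator vanishes. Indeed, either $Q_e^2\ge4$, or $\pm Q_e=p_1-Q'=Q''-p_2$ with non-empty sums $Q',Q''$ of outgoing momenta. In the second case, $Q_e^2=1$ would force $p_1$ or $p_2$ to have mass at least two.

\begin{theorem}\label{thm:amplitudes}
Let $\Psi=\psi_1\otimes\psi_2$ and $\Psi'=\psi_1'\otimes\dots\otimes\psi_k'$ be formed from $k+2$ wave packets. As $g\to0$,
\begin{align}\label{born}
 \langle\Psi',S\Psi\rangle=ig^k\int d\mu\;(2\pi)^4\delta\Big(\sum q_j-p_1-p_2\Big)\,\overline{\hat\Psi'}\,\hat\Psi\;\mathcal T_k+o(g^k)\,,
\end{align}
where $d\mu$ is the product of the measures $(2\pi)^{-3}(2\om)^{-1/2}d^3p$. For all sufficiently small $g\ne0$, the S-matrix has non-zero two-particle matrix elements between disjoint sets of momenta, and non-zero matrix elements between two and three particles.
\end{theorem}
\begin{proof}
Insert \eqref{hr} into $\langle\Om_+\Psi',\Om_-\Psi\rangle$. Choose the $k+2$ times as fixed multiples of $t$, strictly decreasing from left to right in the resulting expectation value. Call its test function $F_{t,g}$. A partition with several blocks has a block with at most one incoming particle. That block vanishes, by conservation of energy and momentum and disjointness of the supports. Let $\W^{(k)}$ be the $k$-th Taylor coefficient of $\W^T_{k+2}$. By Lemma~\ref{lem:smooth} and Corollary~\ref{cor:spectrum}, there is $M$ such that
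\[
 \langle\Psi',S\Psi\rangle=\W^T_{k+2}(F_{t,g})+O(t^{-\infty})=g^k\,\W^{(k)}(F_{t,0})+O(|g|^{k+1/3}t^M)+O(t^{-\infty})\,.
\]
We take $t=|g|^{-1/(6M)}$, and it remains to compute $\lim_{t\to\infty}\W^{(k)}(F_{t,0})$.

For ${\rm Re}\,\zeta>0$ and fixed spatial momenta adding up to zero, put
\[
 \tau_\zeta(t_1,\dots,t_{k+2}):=\zeta^k\sum_{\rm trees}\int d^ks\,\prod_e\frac{e^{-\zeta\om_e|\Delta_e|}}{2\om_e}\,.
\]
Here $s$ denotes the times of the inner vertices, and $\Delta_e$ is the time difference along the edge $e$. Split the integral according to the order of all times. Vertices earlier or later than all $t_j$ then yield factors $(\zeta\sum\om_e)^{-1}$, and the others range over a bounded set. So $\tau_\zeta$ is continuous and polynomially bounded up to $\zeta=i$.

For $t_1>\dots>t_{k+2}$ and $\zeta>0$, the function $\tau_\zeta$ is the Euclidean tree sum. Thus it equals $\W^{(k)}$ at $z_j=\zeta(t_j-t_{j+1})$. By continuation in $\zeta$, the real time distribution $\W^{(k)}$ agrees with $\tau_i$ on this region. As $F_{t,0}$ is supported there up to $O(t^{-\infty})$, we may replace $\W^{(k)}$ by $\tau_i$.

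In momentum space, each edge of $\tau_\zeta$ carries $\zeta/(p_0^2+\zeta^2\om^2)$, which tends to $i/(p^2-1+i0)$. Take the support of $\alpha$ small. Then the inner edges are smooth on the support of $\tilde F_{t,0}$, and together with the factor $i^k$ they give $i\mathcal T_k$. Since the velocities of the legs are distinct, the $k+2$ functions $p_0/\om$ are part of a local coordinate system on the manifold of conserved momenta. So the product of the outer edges converges to the product of their limits. The functions $\epsilon=p_0-\om$ are likewise part of a coordinate system. Each leg contributes a factor $ie^{-iT\epsilon}/(\epsilon+i0)$ with $T\ge t$, and this tends to $2\pi\delta(\epsilon)$. This proves \eqref{born}.

For $k=2$, the Mandelstam variables satisfy $\mathsf s\ge4$ and $\mathsf t,\mathsf u\le0$, so that
\[
 \mathcal T_2=\frac1{1-\mathsf s}+\frac1{1-\mathsf t}=\frac{2-\mathsf u}{(\mathsf s-1)(1-\mathsf t)}>0\,.
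\]
For $k=3$, work in the centre of mass frame. Let the outgoing particles have equal energies $\sqrt{y/3}$, $y>3$, and move in the plane orthogonal to the incoming ones. The five trees give
\[
 \mathcal T_3=-\frac2{y(y-1)}+\frac2{y(3y-1)}+\frac1{(y-1)^2}=\frac{3-y}{(y-1)^2(3y-1)}<0\,.
\]
In both cases, non-negative functions concentrated near a configuration with distinct momenta make the integral in \eqref{born} non-zero.
\end{proof}

The production process can be taken arbitrarily close to its threshold. So for $E>3$ and small $g$, it occurs in the range where $S$ is unitary.

\subsection{Removing the twist}\label{sec:net}

It remains to pass from twisted locality to wedge-locality. In a wedge-local net, collision states are defined relative to a wedge $W$ \cite{BS08,Due18}. They are the limits in \eqref{hr} at equal times, with Haag-Ruelle operators built from elements $A\in\fA(W)$ which can be {\em swapped}. This means that $A\Om=A'\Om$ for some $A'$ localized in a translate of $W'$. For $W=W_R$, the first components of the velocities have to decrease from left to right in outgoing states, and to increase in incoming states.

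\begin{theorem}\label{thm:net}
Let $E>3$ and $|g|\le g_E$. There is a positive energy representation $\hat U$ on a Hilbert space $\hat\Hil\supset\Hil$, which extends $U$ and has mass at least $E$ on $\Hil^\perp$, and a wedge-local net $\fA$ with representation $\hat U$ and vacuum $\Om$. For every wedge, the scattering amplitudes of the particles of mass $m$ in this net are matrix elements of the Lorentz invariant operator $S$. For sufficiently small $g\ne0$, they exhibit momentum transfer and particle production.
\end{theorem}
\begin{proof}
Let $\nu$ be a finite measure on $[E,\infty)$ with respect to which both Lebesgue measure and the mass spectral measure of $U$ are absolutely continuous there. Let $\mathcal K$ be the direct integral over $\nu$ of countably infinitely many copies of the representations of spin one. The Bose Fock space over $\mathcal K$ carries a free wedge-local net \cite{BGL02}. Let $\hat\fF$, $\hat U$, $\hat\Hil$ be the tensor product of our model with this one, and $\hat Z:=Z\otimes1$. Then $\hat Z\hat\fF(W')\hat Z\subset\hat\fF(W)'$.

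Let $G_0$ be the group generated by the translations, the boosts in $x_1$-direction and the rotations about the $x_1$-axis. Let $r$ be the rotation by $\pi$ about the $x_3$-axis, so that $rW_R=W_R'$. We construct a unitary $V$, equal to $1$ on the vacuum and on the particles of mass $m$, such that
\begin{align}\label{V}
 V\hat U(\la)V^*=\hat U(\la)\quad(\la\in G_0)\,,\qquad V\hat U(r)V^*=\hat Z\hat U(r)\,.
\end{align}
Let $\mathcal N:=\ker(\hat Z+1)\oplus(\Om\otimes\mathcal K)$. On $\mathcal N^\perp$ we have $\hat Z=1$, and put $V=1$.

Decompose $\mathcal N$ according to the mass $\mu$. Almost every fibre contains infinitely many irreducible representations of non-zero spin. For $\mu<E$ this follows from Theorem~\ref{thm:complete} and Proposition~\ref{prop:moller}: the spectrum is absolutely continuous and starts at $2m$, and the antisymmetric two-particle states contain all odd spins. For $\mu\ge E$ it follows from the choice of $\mathcal K$, since tensor products of massive representations have absolutely continuous mass spectrum.

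Almost every momentum of mass $\mu$ arises from the momentum at rest by a unique product $\la b$. Here $b$ is a boost in positive $x_3$-direction, and $\la$ is a Lorentz transformation in $G_0$. Use these products to realize the fibre as $L^2$ of the mass shell, tensored with a space carrying a representation $D_\mu$ of the rotation group. Then $G_0$ acts on the first factor only, and $\hat Z$ acts as an operator $Z_\mu$ on the second. Since $r$ normalizes $G_0$ and commutes with $b$, it acts geometrically on the first factor and by $D_\mu(r)$ on the second.

A rotation by $\pi$ has both eigenvalues $\pm1$ in every non-zero integer spin. So $D_\mu(r)$ and $Z_\mu D_\mu(r)$ are selfadjoint unitaries whose eigenspaces are all infinite dimensional. A measurable family of unitaries carrying the first into the second defines $V$ on $\mathcal N$.

For Poincar\'e transformations $\la$, we now put
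\begin{align}
 \fA(\la W_R):=\hat U(\la)\,V^*\hat\fF(W_R)V\,\hat U(\la)^*\,.
\end{align}
Any $\la$ with $\la W_R\subset W_R$ lies in $G_0$, and for $\la\in G_0$ this algebra is $V^*\hat\fF(\la W_R)V$. So the net is well-defined, isotonous and covariant, and $\Om$ is cyclic. Locality follows from \eqref{V},
\[
 \fA(W_R')=V^*\hat Z\hat\fF(W_R')\hat ZV\subset V^*\hat\fF(W_R)'V=\fA(W_R)'\,.
\]

For $f\in C_0^\infty(W_R)$, the operator $V^*\phi(f)V\in\fA(W_R)$ can be swapped with $V^*\phi'(f)V$. Choose $f$ such that $\tilde f$ has no zeros on the relevant compact set of momenta. As $V$ commutes with the translations, smearing this operator produces $V^*B_t(\psi)V$, with one-particle vector $\psi$. So the collision states relative to $W_R$ are $V^*\Om_\pm\Psi$ with ordered $\Psi$, and their scalar products are $\langle\Psi',S\Psi\rangle$. For $\la W_R$, the same holds with $\hat U(\la)V\hat U(\la)^*$ in place of $V$.

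Finally, the configurations in the proof of Theorem~\ref{thm:amplitudes} can be rotated into the order required for $W_R$. For $k=2$, it suffices that the incoming and outgoing directions in the centre of mass frame are not parallel. For $k=3$, the incoming direction is orthogonal to the plane of the outgoing ones, so the two orders can be arranged independently.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that wedge-locality, Poincar\'e covariance and positivity of the energy are compatible, in four dimensions, with Lorentz invariant scattering, momentum transfer and particle production. The absence of these features in warped convolutions is therefore a property of that deformation, and not a consequence of the axioms. The field underlying our nets is twisted local at all distances. At weak coupling it has a complete particle interpretation up to any prescribed energy.

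The result has definite limits. The twist is not of Bose/Fermi type, and we make no claim that the intersections of the wedge algebras $\fA(W)$ are non-trivial. So we have not constructed an interacting Haag-Kastler net. The collision states belonging to one wedge are those with ordered velocities, and they form a proper subspace of the unsymmetrized Fock space. Completeness refers to all orders, which are accessible through the twisted local field. Also, our bound $g_E$ decreases with $E$. Completeness at all energies for one fixed coupling remains open. By the proof of Theorem~\ref{thm:net}, it would make the auxiliary free fields unnecessary.

Apart from convergence, the positivity argument uses only the splitting of the propagator into a Dirichlet part and a reflection invariant positive definite part. Such a splitting also exists on the four-sphere and on the Euclidean sections of static spacetimes. This suggests looking for models of the present kind on de Sitter space and on the static members of the class studied in \cite{DLM11}. Where boosts are absent, twisted locality will require a different proof.

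{\footnotesize
\begin{thebibliography}{CBNC09}

\bibitem[AV96]{AV96} I.~Ya. Aref'eva and I.~V. Volovich. The master field for QCD and $q$-deformed quantum field theory. {\em Nucl. Phys.} {\bf B462} (1996) 600, hep-th/9510210.

\bibitem[BGL02]{BGL02} R.~Brunetti, D.~Guido, and R.~Longo. Modular localization and Wigner particles. {\em Rev. Math. Phys.} {\bf 14} (2002) 759.

\bibitem[BLS11]{BLS11} D.~Buchholz, G.~Lechner, and S.~J. Summers. Warped convolutions, Rieffel deformations and the construction of quantum field theories. {\em Commun. Math. Phys.} {\bf 304} (2011) 95.

\bibitem[BS08]{BS08} D.~Buchholz and S.~J. Summers. Warped convolutions: a novel tool in the construction of quantum field theories. In {\em Quantum Field Theory and Beyond}, World Scientific, 2008, arXiv:0806.0349.

\bibitem[BT13]{BT13} M.~Bischoff and Y.~Tanimoto. Construction of wedge-local nets of observables through Longo-Witten endomorphisms II. {\em Commun. Math. Phys.} {\bf 317} (2013) 667.

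\bibitem[CBNC09]{CBNC09} J.~Cousty, G.~Bertrand, L.~Najman, and M.~Couprie. Watershed cuts: minimum spanning forests and the drop of water principle. {\em IEEE Trans. Pattern Anal. Mach. Intell.} {\bf 31} (2009) 1362.

\bibitem[CD82]{CD82} M.~Combescure and F.~Dunlop. Three-body asymptotic completeness for $P(\phi)_2$ models. {\em Commun. Math. Phys.} {\bf 85} (1982) 381.

\bibitem[CI02]{CI02} M.~Campanino and D.~Ioffe. Ornstein-Zernike theory for the Bernoulli bond percolation on $\mathbb Z^d$. {\em Ann. Probab.} {\bf 30} (2002) 652.

\bibitem[CL23]{CL23} R.~Correa da Silva and G.~Lechner. Modular structure and inclusions of twisted Araki-Woods algebras. {\em Commun. Math. Phys.} (2023), arXiv:2212.02298.

\bibitem[DD23]{DD23} M.~Duell and W.~Dybalski. Asymptotic completeness in a class of massive wedge-local quantum field theories in any dimension. {\em Commun. Math. Phys.} (2023).

\bibitem[DLM11]{DLM11} C.~Dappiaggi, G.~Lechner, and E.~Morfa-Morales. Deformations of quantum field theories on spacetimes with Killing vector fields. {\em Commun. Math. Phys.} {\bf 305} (2011) 99, arXiv:1006.3548.

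\bibitem[Due18]{Due18} M.~Duell. $N$-particle scattering in relativistic wedge-local quantum field theory. {\em Commun. Math. Phys.} {\bf 364} (2018) 203, arXiv:1711.02569.

\bibitem[Edm71]{Edm71} J.~Edmonds. Matroids and the greedy algorithm. {\em Math. Programming} {\bf 1} (1971) 127.

\bibitem[EEF76]{EEF76} J.-P. Eckmann, H.~Epstein, and J.~Fr\"ohlich. Asymptotic perturbation expansion for the S-matrix and the definition of time ordered functions in relativistic quantum field models. {\em Ann. Inst. H. Poincar\'e} {\bf A25} (1976) 1.

\bibitem[Fil96]{Fil96} T.~Filk. Divergencies in a field theory on quantum space. {\em Phys. Lett.} {\bf B376} (1996) 53.

\bibitem[GL07]{GL07} H.~Grosse and G.~Lechner. Wedge-local quantum fields and noncommutative Minkowski space. {\em JHEP} {\bf 11} (2007) 012.

\bibitem[GSW18]{GSW18} H.~Grosse, A.~Sako, and R.~Wulkenhaar. The $\Phi^3_4$ and $\Phi^3_6$ matricial QFT models have reflection positive two-point function. {\em Nucl. Phys.} {\bf B926} (2018) 20, arXiv:1612.07584.

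\bibitem[Hep65]{Hep65} K.~Hepp. On the connection between the LSZ and Wightman quantum field theory. {\em Commun. Math. Phys.} {\bf 1} (1965) 95.

\bibitem[HS99]{HS99} M.~B. Halpern and C.~Schwartz. The algebras of large $N$ matrix mechanics. {\em Int. J. Mod. Phys.} {\bf A14} (1999) 3059, hep-th/9809197.

\bibitem[IO72]{IO72} R.~J. Iorio and M.~O'Carroll. Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials. {\em Commun. Math. Phys.} {\bf 27} (1972) 137.

\bibitem[Kat66]{Kat66} T.~Kato. Wave operators and similarity for some non-selfadjoint operators. {\em Math. Ann.} {\bf 162} (1966) 258.

\bibitem[Lec12]{Lec12} G.~Lechner. Deformations of quantum field theories and integrable models. {\em Commun. Math. Phys.} {\bf 312} (2012) 265.

\bibitem[OS73]{OS73} K.~Osterwalder and R.~Schrader. Axioms for Euclidean Green's functions. {\em Commun. Math. Phys.} {\bf 31} (1973) 83.

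\bibitem[Riv84]{Riv84} V.~Rivasseau. Construction and Borel summability of planar 4-dimensional Euclidean field theory. {\em Commun. Math. Phys.} {\bf 95} (1984) 445.

\bibitem[RW14]{RW14} V.~Rivasseau and Z.~Wang. How to resum Feynman graphs. {\em Ann. Henri Poincar\'e} {\bf 15} (2014) 2069.

\bibitem[SZ76]{SZ76} T.~Spencer and F.~Zirilli. Scattering states and bound states in $\lambda P(\phi)_2$. {\em Commun. Math. Phys.} {\bf 49} (1976) 1.

\bibitem[tH82]{tH82} G.~'t~Hooft. On the convergence of planar diagram expansions. {\em Commun. Math. Phys.} {\bf 86} (1982) 449.

\bibitem[tH83]{tH83} G.~'t~Hooft. Rigorous construction of planar diagram field theories in four dimensional Euclidean space. {\em Commun. Math. Phys.} {\bf 88} (1983) 1.

\end{thebibliography}}
\end{document}
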